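\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Af}{{\mathbb{A}_f}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bG}{{\mathbf{G}}}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Williams' conjecture for powers and over the rationals]{Williams' conjecture holds for Cartesian powers and over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that shift equivalent mixing shifts of finite type have topologically
conjugate Cartesian powers, and that they also become conjugate after
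multiplication by a suitable full shift. The second statement proves the
positive rational shift equivalence conjecture: primitive rational matrices
which are shift equivalent over $\Q$ are strong shift equivalent over $\Q_+$.
The proof confines the difference between two products to a neighborhood of
the short periodic orbits of the common factor, where the remaining obstruction
lies in the finite group $K_2(\Z[t]/(t^n))$. Ideal class invariants also
disappear in Cartesian powers: primitive matrices which are conjugate modulo
every integer define shifts with conjugate powers.
\end{abstract}

\maketitle

\section{Introduction and statements}

A square matrix $A$ over $\Z_+$ is the adjacency matrix of a finite directed
graph, whose bi-infinite paths form the shift of finite type $X_A$. The mixing
shifts of finite type are those defined by \emph{primitive} matrices, namely
nonnegative matrices having a strictly positive power. We write $\cong$ for
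topological conjugacy and $X_m$ for the full shift on $m$ symbols. Cartesian
products correspond to tensor products, $X_A\times X_C=X_{A\otimes C}$, and
$X_A^n$ will always denote the Cartesian power $X_{A^{\otimes n}}$.

The classification of these systems rests on two relations introduced by
Williams (see \cite{Wi,LM}). \emph{Strong shift equivalence} over a semiring
is the equivalence relation on square matrices generated by $RS\sim SR$, where
$R$ and $S$ may be rectangular. A \emph{shift equivalence} of lag $\ell\geq 1$
from $A$ to $B$ is a pair $(R,S)$ of matrices over the semiring such that
\begin{equation}\label{SE}
AR=RB,\quad SA=BS,\quad RS=A^{\ell},\quad SR=B^{\ell}.
\end{equation}
When no semiring is mentioned it is understood to be $\Z_+$. Williams proved
that $X_A\cong X_B$ if and only if $A$ and $B$ are strong shift equivalent.
Shift equivalence is far more tractable. It is decidable (\cite{KR88}), and for
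primitive matrices it coincides with shift equivalence over $\Z$
(\cite{LM}, section 7.3). Williams' conjecture asserted that the two relations
agree. Kim and Roush \cite{KR99} disproved it for primitive matrices, and
Wagoner \cite{Wa} obtained counterexamples by means of an obstruction in $K_2$
of a truncated polynomial ring.

One may then ask how much of the conjugacy class of $X_A$ is remembered by its
Cartesian powers, or by its products with other shifts. Direct factorizations
of shifts of finite type were studied by Lind \cite{Li} and Meyerovitch
\cite{Me}. For measure preserving systems, whether the Cartesian square
determines the system is a question of Thouvenot (see \cite{Ku,Ry}). We will
see that every distinction between shift equivalent mixing shifts is lost in
suitable products.

\begin{theorem}\label{powers}
Let $A$ and $B$ be shift equivalent primitive matrices over $\Z_+$. There
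exists $h\geq 1$ such that
\begin{equation}
X_A^{\,n}\cong X_B^{\,n}
\end{equation}
for all sufficiently large multiples $n$ of $h$.
\end{theorem}

\begin{remark}
The corresponding statement for iterates, $X_{A^n}\cong X_{B^n}$ for
$n\geq\ell$, is classical and follows at once from (\ref{SE}). A tensor power
of $(R,S)$, on the other hand, still has lag $\ell$.
\end{remark}

The little shift equivalence conjecture (see \cite{Bo}) predicts that a mixing
shift of finite type with the zeta function of a full shift is conjugate to
it. We obtain this up to a Cartesian power.

\begin{corollary}\label{little}
If $A$ is a primitive matrix over $\Z_+$ and $\det(I-tA)=1-qt$, then some
Cartesian power of $X_A$ is conjugate to a full shift.
\end{corollary}

\begin{proof}
For large $\ell$ the matrix $A^\ell$ has rank one, so that $A^\ell=RS$ for a
column $R$ and a row $S$ over $\Z_+$. This pair is a shift equivalence from $A$
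to the $1$-by-$1$ matrix $(q)$.
\end{proof}

Our second result concerns products with full shifts.

\begin{theorem}\label{full}
Let $A$ and $B$ be shift equivalent primitive matrices over $\Z_+$. There
exists $m_0\geq 1$ such that
\begin{equation}
X_A\times X_m\cong X_B\times X_m
\end{equation}
for all sufficiently large multiples $m$ of $m_0$.
\end{theorem}

This settles the positive rational shift equivalence conjecture (see
\cite{Bo,BKR}), which states that strictly positive rational matrices that are
shift equivalent over $\Q_+$ are strong shift equivalent over $\Q_+$. In fact
primitivity is enough.

\begin{corollary}\label{rational}
Two primitive rational matrices are strong shift equivalent over $\Q_+$ if and
only if they are shift equivalent over $\Q$, that is, if and only if their
Jordan forms agree away from the eigenvalue $0$. For integral matrices $A,B$
this is also equivalent to $X_A\times X_m\cong X_B\times X_m$ for some $m$.
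\end{corollary}

\begin{proof}
Let $(R,S)$ be a shift equivalence over $\Q$. Replacing $S$ by $SA$ we can
assume $\ell\geq 2$. If $q$ is a common denominator for $A,B,R,S$, then
$(qR,q^{\ell-1}S)$ is a shift equivalence over $\Z$ between the primitive
matrices $qA$ and $qB$. By Theorem \ref{full} and Williams' theorem, $mqA$ and
$mqB$ are strong shift equivalent over $\Z_+$ for some $m$. Dividing one factor
in each step by $mq$ gives a strong shift equivalence from $A$ to $B$ over
$\Q_+$. The converse implications hold because strong shift equivalence
implies shift equivalence.
\end{proof}

Earlier progress on the conjecture came from the path method of Kim and Roush
\cite{KR91}, developed further by Boyle, Kim and Roush \cite{BKR}. That method
applies to positive matrices joined by a path of positive, mutually similar
real matrices, and it settles the case of a single nonzero eigenvalue. Our
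argument does not use real deformations.

We work instead with the polynomial matrices of Kim, Roush and Wagoner
\cite{KRW} and of Boyle and Wagoner \cite{BW}. In that setting a conjugacy is
given by a chain of elementary operations over $\Z[t]$ leading from $I-tA$ to
$I-tB$ through matrices $I-H$ with $H$ nonnegative. A \emph{$d$-path} is such a
chain in which only the coefficients of $H$ of degree less than $d$ are
required to be nonnegative; the precise definition is in section
\ref{prelim}. A shift equivalence $(R,S)$ of lag $\ell$ gives isomorphisms of
$\Z[t]$-modules
\begin{equation}\label{Riso}
R:\coker(I-t^kB^k)\to\coker(I-t^kA^k),\qquad k\geq 1,
\end{equation}
since $A$ and $B$ act invertibly on these cokernels. We call it
\emph{$d$-realizable with multiplicity $h$} if, for each $1\leq k<\ell$, some
$d$-path from $(I-t^kA^k)^{\oplus h}$ to $(I-t^kB^k)^{\oplus h}$ induces the
inverse of $R^{\oplus h}$ on cokernels. Both theorems follow from the next two
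statements.

\begin{proposition}\label{product}
For all $\ell,c\geq1$ there exists $d=d(\ell,c)$ with the following property.
Let $A,B$ be matrices over $\Z_+$ such that $A^c$ and $B^c$ are strictly
positive, related by a shift equivalence of lag $\ell$ which is $d$-realizable
with multiplicity $h$. Then there exists $K$ such that
\[X_A\times X_C\cong X_B\times X_C\]
for every square matrix $C$ over $\Z_+$ satisfying:
\begin{enumerate}
\item all entries of $C^c$ are at least $K$;
\item for each $k<\ell$, the number of periodic orbits of length $k$ in $X_C$
is divisible by $h$.
\end{enumerate}
\end{proposition}

It is essential that $d$ does not depend on $A$, $B$ or $h$, and that $K$ does
not depend on the size of $C$.

\begin{proposition}\label{torsion}
Let $d\geq1$ and $h=(2d)!$. Every shift equivalence $(R,S)$ is $d$-realizable
with multiplicity $h$, and its tensor power $(R^{\otimes h},S^{\otimes h})$ is
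$d$-realizable with multiplicity $1$.
\end{proposition}

The obstruction which has to be removed in Proposition \ref{torsion} is of the
kind introduced by Wagoner in \cite{Wa}. We will not compute it, as it suffices
to know that it lies in a finite group.

Cartesian powers also forget some invariants of shift equivalence itself. Two
integral $r$-by-$r$ matrices are \emph{locally conjugate} if they are conjugate
under $GL(r,\Z/m\Z)$ for every $m$.

\begin{theorem}\label{local}
If the primitive matrices $A$ and $B$ over $\Z_+$ are locally conjugate, then
$X_A^{\,n}\cong X_B^{\,n}$ for some $n\geq1$.
\end{theorem}

\begin{remark}
Shift equivalent matrices of determinant $\pm1$ are conjugate over $\Z$.
Theorem \ref{local} therefore applies to pairs which are not shift equivalent,
such as Stebe's matrices (\cite{St})
\[
\begin{pmatrix}188&275\\121&177\end{pmatrix},\qquad
\begin{pmatrix}188&11\\3025&177\end{pmatrix},
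\]
or the positive members of the infinite family of locally conjugate,
non-conjugate pairs constructed by Funar in \cite{Fu}.
\end{remark}

The arithmetic part of the proof, which is independent of Theorem
\ref{powers}, already shows that Cartesian square roots are not unique.

\begin{corollary}\label{squares}
For every $N$ there exist $N$ mixing shifts of finite type, no two of them
shift equivalent, whose Cartesian squares are all conjugate.
\end{corollary}

\section{Preliminaries about polynomial matrices}\label{prelim}

\subsection{Graphs and unfoldings}
The material of this subsection comes from \cite{KRW,BW}, apart from the
truncation at degree $d$. Set $\Lambda=\Z[t]$. For a matrix $H$ over $\Lambda$
or $\Z[[t]]$ and $1\leq d\leq\infty$, let $[H]_d$ be the sum of its terms of
degree less than $d$. We write $H\geq_d0$ if all coefficients of $[H]_d$ are
nonnegative, and omit the subscript when $d=\infty$. Let $\M_d$ be the set of
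square matrices $M=I-H$ over $\Lambda$ such that $H\geq_d0$ and $H(0)$ is
nilpotent. Such a matrix is invertible over $\Z[[t]]$, and
$M^{-1}=\sum_j H^j\geq_d0$.

When $I-H\in\M_\infty$ we call $H$ a \emph{graph}. The coefficient of $t^a$ in
$H_{ij}$ is the number of edges of degree $a$ from $i$ to $j$, and no cycle has
total degree $0$. A graph defines a shift of finite type, whose points are the
bi-infinite journeys in which an edge of degree $a$ takes $a$ units of time.
The graph $tA$ defines $X_A$. We call two graphs, or the two matrices $I-H$,
conjugate if their shifts are conjugate.

Denote by $e_{ij}(x)$, $i\neq j$, the elementary matrices. Passing from $I-H$
to $e_{ij}(t^a)(I-H)$ deletes one edge of degree $a$ from $i$ to $j$ and adds
its composites with all edges leaving $j$. Passing to $(I-H)e_{ij}(t^a)$
deletes the same edge and adds its composites with all edges entering $i$. We
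call these operations the row and column \emph{unfoldings} of the edge.

\begin{lemma}\label{edge}
Let $M=I-H\in\M_d$. Each of $e_{ij}(t^a)M$ and $Me_{ij}(t^a)$ belongs to $\M_d$
if and only if $H_{ij}-t^a\geq_d0$. If this holds and $d=\infty$, both are
conjugate to $M$.
\end{lemma}

\begin{proof}
The diagonal of $H(0)$ vanishes, so the coefficient of $t^a$ in $H_{ij}$
decreases by exactly one. All other changes add terms which are $\geq_d0$. New
edges of degree $0$ are composites of old ones, so nilpotence is preserved. The
last assertion is the basic construction of \cite{BW}: merge each occurrence
of the edge with its successor, respectively its predecessor. The merged pairs
do not overlap, because $i\neq j$.
\end{proof}

We will use three consequences.

\begin{enumerate}
\item[(a)] Let $T\geq0$ be supported on a block $N\times N'$ with
$N\cap N'=\emptyset$, and suppose $H-T\geq_d0$. Then multiplication by $I+T$ on
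either side is a succession of unfoldings within $\M_d$. Indeed the
corresponding elementary matrices commute, and each of them deletes only its
own edge.
\item[(b)] A vertex without loops can be \emph{eliminated} from a graph. Row
unfoldings of its incoming edges, followed by column unfoldings of its outgoing
edges, leave it isolated. In particular, subdividing an edge does not change
the conjugacy class.
\item[(c)] If $H_1,H_2\geq0$ and $H_1H_2$ is a graph, then it is conjugate to
$H_2H_1$. Both arise by eliminating vertices from
$\left(\begin{smallmatrix}0&H_1\\H_2&0\end{smallmatrix}\right)$.
\end{enumerate}

A \emph{$d$-path} from $M_0$ to $M_1$ is a finite sequence in $\M_d$ leading
from $M_0\oplus I$ to $M_1\oplus I$, with identity blocks of suitable sizes.
Each step is a multiplication on one side by some $e_{ij}(\pm t^a)$, $a\geq0$,
or a simultaneous permutation of rows and columns. Multiplying the steps gives
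\begin{equation}
E(M_0\oplus I)F=M_1\oplus I,
\end{equation}
and $E$ induces an isomorphism $\coker M_0\to\coker M_1$. Here matrices act on
column vectors. Paths can be reversed, concatenated and added directly.

\subsection{Relative $K_1$}
All linear groups below are stable. For an ideal $J\subset\Lambda$, let
$SL(\Lambda,J)$ be the congruence subgroup of level $J$. Let $E(J)$ be the
subgroup generated by the $e_{ij}(x)$ with $x\in J$, and $E(\Lambda,J)$ its
normal closure in $GL(\Lambda)$. Then
\[SK_1(\Lambda,J)=SL(\Lambda,J)/E(\Lambda,J)\]
is an abelian group. Its addition is induced both by products and by direct
sums, and conjugation by $GL(\Lambda)$ acts trivially on it (\cite{Ba}, chapter
V). We recall the standard inclusion
\begin{equation}\label{square}
E(\Lambda,J^2)\subset E(J).
\end{equation}
To see it, let $x,y\in J$ and $\gamma\in GL(\Lambda)$. Write
$e_{ij}(xy)=[e_{ik}(x),e_{kj}(y)]$ with $k$ outside the support of $\gamma$. The
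conjugates of $e_{ik}(x)$ and $e_{kj}(y)$ by $\gamma$ are products of elementary
matrices in column $k$, respectively row $k$, with entries in $J$.

\begin{lemma}\label{finite}
The group $SK_1(\Lambda,(t^n))$ is annihilated by $n!$.
\end{lemma}

\begin{proof}
We have $SK_1(\Lambda)=0$ by the Bass--Heller--Swan theorem (see \cite{Ba}).
The exact sequence of an ideal (\cite{Mi}, section 6) thus identifies
$SK_1(\Lambda,(t^n))$ with the cokernel of $K_2(\Lambda)\to K_2(\Lambda/(t^n))$.
This is a quotient of $K_2(\Lambda/(t^n))/K_2(\Z)$, which has order $n!$ by a
theorem of Geller and Roberts (\cite{GR}, see also \cite{AGH}).
\end{proof}

\section{Proof of Proposition \ref{product}}

\subsection{Outline of the proof}
We view $X_A\times X_C$ as a copy of $A$ placed over each vertex of a graph
presenting $X_C$, and replace $A$ by $B$ over one vertex after another. The
relations (\ref{SE}) allow this, except at vertices lying on a cycle of degree
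less than $\ell$. At those vertices we follow a $d$-path. Its negative
coefficients are absorbed by the many excursions through the rest of $X_C$.
Hiding negative terms behind a large supply of long paths is an idea which
appears in \cite{KRW}. We need a form of it which is uniform in the ambient
graph.

\subsection{Replacing a subsystem in a rich environment}
Fix $g\geq1$, set $d=3g$, and fix two disjoint nonempty finite sets $P$ and
$P'$, the entrances and the exits. A \emph{system} is a quadruple
$\sigma=(M,U,V,W)$, where $M\in\M_d$ is indexed by a finite set $N$ of inner
vertices and
\[U\in\Lambda^{N\times P'},\qquad V\in\Lambda^{P\times N},\qquad
W\in\Lambda^{P\times P'}.\]
Its \emph{transfer function} is $W+VM^{-1}U$. A matrix indexed by $N\times P'$
is \emph{anchored} if each of its rows has a nonzero coefficient of degree at
most $g$. For a matrix indexed by $P\times N$ we require the same of each
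column.

An \emph{environment} is a graph $Q$ whose vertex set contains $P\cup P'$ and
is disjoint from $N$, and in which no edge of degree $0$ begins or ends in
$P\cup P'$. It is \emph{$K$-rich} if
\begin{equation}
Q_{uv}\geq K(t^g+t^{g+1}+\cdots+t^K)\qquad\text{for all } u,v\in P\cup P'.
\end{equation}
Extending $U,V,W$ by zeros, we put
\begin{equation}
\bM(\sigma,Q)=\begin{pmatrix}M&-U\\-V&I-Q-W\end{pmatrix}.
\end{equation}

\begin{lemma}\label{absorb}
For $i=0,1$ let $\sigma_i=(M_i,U_i,V_i,0)$ be a system such that
$M_i\in\M_\infty$ and $U_i,V_i$ are nonnegative and anchored. Assume that:
\begin{enumerate}
\item the two transfer functions are equal;
\item the columns of $U_1$ generate $\coker M_1$;
\item some $d$-path from $M_0$ to $M_1$ takes the class of each column of $U_0$
to the class of the corresponding column of $U_1$.
\end{enumerate}
Then there exists $K$ such that $\bM(\sigma_0,Q)$ and $\bM(\sigma_1,Q)$ are
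conjugate for every $K$-rich environment $Q$.
\end{lemma}

\begin{proof}
Call a system \emph{tame} if $U$ and $V$ are anchored, $U,V\geq_d0$ and
$W\geq_g0$. A \emph{shunt} for a tame system is a pair of anchored matrices
$\alpha,\beta\geq0$ such that $U-\alpha\geq_d0$ and $V-\beta\geq_d0$. For
example $([U]_d,[V]_d)$ is a shunt. Since $P\cap P'=\emptyset$, the products
$\alpha V$, $U\beta$, $\alpha\beta$, $\alpha W$ and $W\beta$ vanish. Hence the
matrix
\[
\bM^{\alpha,\beta}(\sigma)=
\begin{pmatrix}I&\alpha\\0&I\end{pmatrix}\bM(\sigma,Q)
\begin{pmatrix}I&0\\\beta&I\end{pmatrix}
\]
is given by
\begin{equation}\label{repair}
\bM^{\alpha,\beta}(\sigma)=I-
\begin{pmatrix}
(I-M)+\alpha Q\beta&(U-\alpha)+\alpha Q\\
(V-\beta)+Q\beta&Q+W
\end{pmatrix}.
\end{equation}
Suppose that $Q$ is $K$-rich. In all degrees from $3g$ to $K$, the coefficients
of $\alpha Q\beta$, of the $N\times P'$ block of $\alpha Q$ and of the
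$P\times N$ block of $Q\beta$ are at least $K$. The negative terms of $I-M$,
$U-\alpha$ and $V-\beta$ have degree at least $3g$, and those of $W$ have degree
at least $g$. The last matrix in (\ref{repair}) is therefore nonnegative once
$K$ exceeds a bound depending only on $\sigma,\alpha,\beta$. It has no cycle of
degree $0$, because no edge of degree $0$ enters $P$ or leaves $P'$. Thus
$\bM^{\alpha,\beta}(\sigma)\in\M_\infty$.

The argument below involves finitely many systems and shunts, all chosen
independently of $Q$. We take $K$ large enough for all of them.

\vspace{0.1cm}
\emph{Step 1: changing the shunt.} If $(\alpha,\beta)$ and $(\alpha',\beta')$
are shunts, so is their coefficientwise maximum. Each of them can be increased
to this maximum one monomial at a time, through shunts. Every such step
multiplies (\ref{repair}) by one elementary matrix, so it is a conjugacy by
Lemma \ref{edge}. The conjugacy class of (\ref{repair}) thus depends only on
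$\sigma$ and $Q$. We write $\sigma\approx\sigma'$ if two tame systems give the
same class for all sufficiently rich $Q$.

\vspace{0.1cm}
\emph{Step 2: inner unfoldings.} Let $\sigma$ be tame and let $e=e_{ij}(t^a)$
satisfy $eM\in\M_d$. Then $\sigma'=(eM,eU,V,W)$ is tame, with shunt
$(e\alpha,\beta)$, and
\[\bM^{e\alpha,\beta}(\sigma')=(e\oplus I)\,\bM^{\alpha,\beta}(\sigma).\]
Hence $\sigma\approx\sigma'$. In the same way $\sigma\approx(Me,U,Ve,W)$ if
$Me\in\M_d$.

\vspace{0.1cm}
\emph{Step 3: moving the exits and entrances.} The additive groups
$\Lambda^{N\times P'}$ and $\Lambda^{P\times N}$ act on systems by
\begin{equation}
\sigma\cdot w=(M,\,U-Mw,\,V,\,W+Vw),\qquad
z\cdot\sigma=(M,\,U,\,V-zM,\,W+zU).
\end{equation}
These actions commute and preserve the transfer function. By an \emph{orbit} we
mean an orbit of the joint action.

Let $w$ have a single nonzero entry, equal to $t^a$. We claim that if $\sigma$
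and $\sigma\cdot w$ are tame and have a common shunt $(\alpha,\beta)$, then
$\sigma\approx\sigma\cdot w$. Using $w\beta=0$ one checks that
\begin{equation}\label{port}
\bM^{\alpha,\beta}(\sigma)\begin{pmatrix}I&w\\0&I\end{pmatrix}
=\bM^{\alpha,\beta}(\sigma\cdot w)\begin{pmatrix}I&0\\0&I+\beta w\end{pmatrix}.
\end{equation}
In the graph of $\bM^{\alpha,\beta}(\sigma\cdot w)$ the edges from $P$ to $P'$
are given by $Q+W+Vw$. This dominates $\beta w$ for large $K$, since
$W+(V-\beta)w\geq_g0$. By (a), the right side of (\ref{port}) lies in
$\M_\infty$ and is conjugate to $\bM^{\alpha,\beta}(\sigma\cdot w)$. Lemma
\ref{edge} then shows that the left side is conjugate to
$\bM^{\alpha,\beta}(\sigma)$. This proves the claim, and the corresponding claim
for $z$ follows by transposition.

\vspace{0.1cm}
\emph{Step 4: tame systems in the same orbit are equivalent.} Suppose first that
$\sigma$ is tame and $[U]_d=U'+U''$, where $U',U''\geq0$ and $U'$ is anchored.
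We claim that
\begin{equation}\label{drain}
\sigma\approx\sigma\cdot[M^{-1}U'']_d .
\end{equation}
As long as $U''\neq0$, choose a monomial $w$ occurring in $U''$ and replace
$\sigma$ by $\sigma\cdot w$. This replaces $U''$ by
$[U''-w+(I-M)w]_d\geq0$, and adds $Vw\geq_d0$ to $W$. The new system is tame and
$(U',[V]_d)$ is a common shunt, so Step 3 applies. Each such move subtracts $w$
from the nonnegative matrix $[M^{-1}U'']_d$. The process therefore stops with
$U''=0$, which proves (\ref{drain}).

Let $\mathbf 1$ denote a matrix all of whose entries are $1$. Given a tame
$\sigma$, set $w_0=[M^{-1}t^g\mathbf 1]_d$ and $\sigma'=\sigma\cdot(-w_0)$. The
second component of $\sigma'$ is congruent to $U+t^g\mathbf 1$ modulo $t^d$, and
$Vw_0\equiv0$ modulo $t^g$. Hence $\sigma'$ is tame. Applying (\ref{drain}) to
$\sigma'$ with $U''=t^g\mathbf 1$ gives $\sigma'\approx\sigma$. Applying it with
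$U''=[U]_d$ gives an equivalent tame system whose second component is congruent
to $t^g\mathbf 1$. After treating $V$ in the same way we find that $\sigma$ is
equivalent to a tame system of its orbit satisfying
\begin{equation}\label{normal}
U\equiv t^g\mathbf 1,\qquad V\equiv t^g\mathbf 1\pmod{t^d}.
\end{equation}
Two such systems in one orbit differ by matrices $w,z\equiv0$ modulo $t^d$,
because $M$ is invertible modulo $t^d$. We can pass from one to the other one
monomial at a time, with the common shunt $(t^g\mathbf 1,t^g\mathbf 1)$. They
are therefore equivalent by Step 3.

Observe also that every orbit whose transfer function is nonnegative contains a
tame system. Indeed it contains a system satisfying (\ref{normal}), and then $W$
is congruent to the transfer function modulo $t^{2g}$.

\vspace{0.1cm}
\emph{Step 5: following the path.} Enlarge $M_0,M_1$ by the identity blocks
needed for the $d$-path, and $U_i,V_i$ by zeros. Transport $\sigma_0$ along the
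path by the formulas of Step 2. This gives a sequence of orbits, all with the
same nonnegative transfer function. By Step 4 each of them determines one class
for $\approx$. Of two consecutive orbits, one is obtained from the other by a
permutation or by a multiplication by some $e_{ij}(t^a)$. Step 2 shows that all
these classes coincide.

The last orbit contains $(M_1,EU_0,V_0F,0)$, where $M_1=EM_0F$. By hypothesis
(3) we have $EU_0=U_1+M_1w$ for some $w$, and then hypothesis (1) gives
\[(V_0F-V_1)M_1^{-1}U_1=-V_0Fw.\]
By hypothesis (2) the columns of $U_1$ and $M_1$ together span the free module
over $\Lambda$. It follows that $z=(V_0F-V_1)M_1^{-1}$ is a polynomial matrix.
Acting by $w$ and $z$ we obtain a system $(M_1,U_1,V_1,W)$, and $W=0$ by
comparison of transfer functions. Thus the last orbit contains $\sigma_1$.

It remains to see that the class attached to the orbit of $\sigma_i$ is that of
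$\bM(\sigma_i,Q)$. Choose $p\in P$ and $p'\in P'$. Use each added inner vertex
to subdivide an edge of $Q$ of degree $2g$ from $p$ to $p'$ into two edges of
degree $g$. The result is $\bM(\sigma,Q)$ for a tame system $\sigma=(M_i,U,V,W)$
in the orbit of $\sigma_i$, with $U,V\geq0$ and with $W$ a multiple of $t^{2g}$.
By (a), it is conjugate to $\bM^{U,V}(\sigma)$.
\end{proof}

\subsection{Colored graphs}
Fix a shift equivalence (\ref{SE}). A \emph{colored graph} is a graph whose
vertices are colored $A$ or $B$, in such a way that every edge from color $B$ to
color $A$ has degree at least $\ell$. Its \emph{lift} is the graph obtained by
replacing each edge of degree $a$ from color $x$ to color $y$ by the block
$t^a\Omega_{xy}(a)$, where
\begin{equation}
\Omega_{AA}(a)=A^a,\quad\Omega_{AB}(a)=A^aR,\quad
\Omega_{BA}(a)=SA^{a-\ell},\quad\Omega_{BB}(a)=B^a.
\end{equation}
By (\ref{SE}) we have $\Omega_{xy}(a)\Omega_{yz}(b)=\Omega_{xz}(a+b)$ whenever
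the left side is defined. An unfolding of a colored graph is again a colored
graph, and by (a) the two lifts are conjugate. The same is then true for the
elimination of a vertex.

The matrices $R$ and $S$ have no zero row or column when $A$ and $B$ are
primitive. If $A^c$ and $B^c$ are strictly positive, it follows that
\begin{equation}\label{positive}
\Omega_{xy}(a)\ \text{is strictly positive for}\ a\geq c+\ell.
\end{equation}

\begin{lemma}\label{recolor}
Let $v$ be a vertex of color $A$ such that every edge of degree less than
$\ell$ leaving $v$ ends at a vertex of color $B$. Then changing the color of $v$
to $B$ gives a colored graph with conjugate lift.
\end{lemma}

\begin{proof}
For each edge leaving $v$ we have $\Omega_{Ay}(a)=R\,\Omega_{By}(a)$. The lift
therefore factors as $(R\oplus I)H$ with $H\geq0$. Since
$\Omega_{xA}(a)R=\Omega_{xB}(a)$, the new lift is $H(R\oplus I)$. Now apply (c).
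\end{proof}

\subsection{Short periodic orbits}
We choose the constants as follows:
\begin{equation}
b=c+5\ell,\qquad r=2b,\qquad g=b+(r+1)\ell,\qquad d(\ell,c)=3g.
\end{equation}
For $1\leq k<\ell$ put $s=t^k$ and consider the systems
\begin{equation}\label{systems}
\sigma_0^k=(I-sA^k,\ sA^kR,\ sA^k,\ 0)^{\oplus h},\qquad
\sigma_1^k=(I-sB^k,\ sB^k,\ sA^kR,\ 0)^{\oplus h}.
\end{equation}
Their second and third components are anchored, and their transfer functions
agree because $AR=RB$. In the cokernels, the columns of $sA^kR$ and $sB^k$ have
the same classes as those of $R$ and $I$ respectively. The realizability
assumption thus shows that Lemma \ref{absorb} applies. Let $K\geq2$ be a constant
which works in that lemma for all $k<\ell$, and let $C$ be as in Proposition
\ref{product}.

Present $X_C$ by the higher block graph $\Gamma_0$ whose vertices are the paths
of length $3\ell$ in the graph of $C$. All its edges have degree $1$. Any two of
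its vertices are joined by at least $K$ paths of each length $\geq c+3\ell$. A
periodic orbit of length $k<\ell$ is a simple cycle of $\Gamma_0$, which we call
a \emph{short cycle}. Mark one vertex on each short cycle.

A path of length less than $\ell$ between marked vertices only runs around a
short cycle. Indeed it spells a word whose prefix and suffix of length $3\ell$
have least periods $k,k'<\ell$ and overlap in at least $k+k'$ letters. By the
Fine--Wilf periodicity lemma $k=k'$, and the whole word has period $k$.

For each marked vertex $v$, perform row unfoldings on the edges of degree less
than $\ell$ which leave $v$ and do not end at $v$, until none remain. Call the
resulting graph $\Gamma_1$. In $\Gamma_1$ each marked vertex has one \emph{short
loop}, of degree $k<\ell$, and its other outgoing edges have degree $\ell$. No
marked vertex was skipped by the unfoldings. Hence the paths between marked
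vertices in $\Gamma_0$ and in $\Gamma_1$ correspond bijectively, with the same
degrees.

\begin{lemma}\label{short}
Color $\Gamma_1$ so that only marked vertices have color $B$. Let $N_0$ be a set
of $h$ marked vertices of color $A$, whose short loops all have degree $k$. Then
changing the color of all vertices of $N_0$ to $B$ gives a conjugate lift.
\end{lemma}

\begin{proof}
Put $s=t^k$. Replace each $v\in N_0$ by five vertices $v^-,p_v,x_v,p'_v,v^+$.
Apart from the short loop, the edges which entered $v$ now enter $v^-$, and those
which left $v$ now leave $v^+$. The short loop is replaced by the following
edges:
\begin{equation}\label{gadget}
\begin{gathered}
v^-\xrightarrow{\,1+s+\cdots+s^{r-1}\,}v^+,\qquad
v^-\xrightarrow{\,s^{r-1}\,}p_v\xrightarrow{\,s\,}v^+,\qquad
v^-\xrightarrow{\,s^{r}\,}p'_v\xrightarrow{\,s\,}v^+,\\
p_v\xrightarrow{\,s\,}x_v,\qquad x_v\xrightarrow{\,s\,}x_v,\qquad
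x_v\xrightarrow{\,s\,}p'_v .
\end{gathered}
\end{equation}
If all five vertices receive the color of $v$, whichever it is, the conjugacy
class of the lift is unchanged. To check this, start from
$v^-\xrightarrow{1}x_v\xrightarrow{1}v^+$ with the loop $s$ at $x_v$, which gives
back $v$ when $v^{\pm}$ are eliminated. Perform $r$ row unfoldings of the edge
$v^-\to x_v$ and then two column unfoldings of the edge $x_v\to v^+$. The result
has edges $1+s+\cdots+s^{r+1}$ from $v^-$ to $v^+$, an edge $s^r$ from $v^-$ to
$x_v$, and an edge $s^2$ from $x_v$ to $v^+$. The same graph results from
eliminating $p_v$ and $p'_v$ in (\ref{gadget}).

Now give $v^-,p_v$ the color $A$ and $p'_v,v^+$ the color $B$. Denote the
resulting colored graph by $\Gamma^A$ or $\Gamma^B$, according to the color given
to all the $x_v$. By Lemma \ref{recolor}, applied to the $v^+$ and then to the
$p'_v$, we can pass from the coloring of the five vertices by $A$ to $\Gamma^A$.
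Applying it to the $p_v$ and then to the $v^-$, we can pass from $\Gamma^B$ to
their coloring by $B$. It remains to compare the lifts of $\Gamma^A$ and
$\Gamma^B$.

Call the vertices $p_v,p'_v$ \emph{ports}, and call \emph{outer} the vertices
other than the ports and the $x_v$. We claim that, for $v,u\in N_0$ and
$a\geq b$, there are at least $K$ paths of degree $a$ from $v^+$ to $u^-$ through
outer vertices.

Assume first that $a<2b$. The graph $\Gamma_0$ is strongly connected and is not a
cycle. It thus has a path of length at most $k$ starting at $v$ whose last edge
is not on the short cycle of $v$. Likewise it has a path of length at most $k$
ending at $u$ whose first edge is not on the short cycle of $u$. Since
$a-2k\geq c+3\ell$, these two paths can be joined in at least $K$ ways into a path
of length $a$. The corresponding paths of $\Gamma_1$ neither begin nor end with a
short loop, and repeat any short loop fewer than $r$ times in succession. Each run
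of short loops at a vertex of $N_0$ can therefore be replaced by one of the direct
edges in (\ref{gadget}). This gives the required paths. If $a\geq2b$, write $a$ as
a sum of integers from $[b,2b)$ and concatenate such paths along the edge
$u^-\to u^+$ of degree $0$. The claim follows.

Consequently any two ports are joined by at least $K$ paths of each degree
$\geq g$ whose interior vertices are outer. Perform row unfoldings on the edges of
degree at most $K$ from ports to outer vertices, until none remain. This process
terminates, since there are only finitely many paths of bounded degree. It is the
same for $\Gamma^A$ and $\Gamma^B$, and it does not change the edges incident to
the $x_v$. Afterwards any two ports are joined by at least $K$ edges of each degree
from $g$ to $K$.

Let $Q$ be the lift of this graph with the $x_v$ removed. Let $P$ and $P'$ be the
sets of vertices lying over the $p_v$ and the $p'_v$ respectively. All edges at
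ports have positive degree, so $Q$ is an environment, and it is $K$-rich by
(\ref{positive}). The two lifts to be compared have matrices $\bM(\sigma^k_0,Q)$
and $\bM(\sigma^k_1,Q)$, with the systems (\ref{systems}). They are conjugate by the
choice of $K$.
\end{proof}

\subsection{End of the proof of Proposition \ref{product}}
When all vertices of $\Gamma_1$ have color $A$, its lift defines $X_A\times X_C$ up
to conjugacy. By hypothesis (2), the marked vertices can be partitioned into sets
$N_0$ as in Lemma \ref{short}. We may therefore give all of them the color $B$.

Let $v$ be a vertex which still has color $A$. Perform row unfoldings on the edges
of degree less than $\ell$ from $v$ to other vertices of color $A$, until none
remain. This terminates because all degrees are positive. The underlying graph
still presents $X_C$, and the short loops at the marked vertices account for all
its periodic orbits of length less than $\ell$. Hence $v$ has no loop of degree less
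than $\ell$, and Lemma \ref{recolor} allows us to change its color. Repeating this we
reach a graph all of whose vertices have color $B$. It was obtained from $\Gamma_0$
by unfoldings, so its lift defines $X_B\times X_C$ up to conjugacy. \qed

\section{Proof of Proposition \ref{torsion}}

\subsection{Conjugacy up to a congruence matrix}
We first make two matrices with the same determinant agree to a prescribed order.

\begin{lemma}\label{separate}
Let $H$ be a graph with $H(0)=0$ and let $n\geq1$. There is an $\infty$-path from
$I-H$ to a matrix congruent modulo $t^n$ to
\[{\rm diag}(1-t^{k_1},\ldots,1-t^{k_j})\oplus I,\qquad 1\leq k_i<n.\]
The multiset $\{k_i\}$ is determined by $\det(I-H)$.
\end{lemma}

\begin{proof}
Suppose that $H=H_0+H'$, where $H_0$ is diagonal with entries $0$ or $t^k$,
$1\leq k<n$, and all edges of $H'$ have degree at least $a$, with $1\leq a<n$.
Initially $H_0=0$ and $a=1$. It is enough to remove one edge of degree $a$ from
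$H'$, at the cost of adding to $H'$ edges of higher degree.

If the edge is not a loop, its row unfolding does this. If it is a loop at $i$,
subdivide it into an edge $i\to u$ of degree $0$ and an edge $u\to i$ of degree
$a$, where $u$ is a new vertex. The row unfolding of $u\to i$ gives $u$ one loop of
degree $a$, which we put in $H_0$, and otherwise only outgoing edges of higher
degree. Two successive row unfoldings of the edge $i\to u$ of least degree then
replace it by edges of degree greater than $a$.

The determinant is constant along a path, and the product $\prod_i(1-t^{k_i})$
modulo $t^n$ determines the $k_i$.
\end{proof}

The next statement is a congruence version of a classical lemma of Fitting
\cite{Fi}; see \cite{BS} for the role of that lemma in shift equivalence.

\begin{lemma}\label{fitting}
Let $M_0,M_1\in\M_\infty$ have the same size and be congruent modulo $t^n$. For
every isomorphism $\varphi:\coker M_0\to\coker M_1$ there exist
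$E,F\in SL(\Lambda,(t^n))$ such that $E(M_0\oplus I)F=M_1\oplus I$ and $E$ induces
$\varphi$.
\end{lemma}

\begin{proof}
Lift $\varphi$ and $\varphi^{-1}$ to matrices $\Phi$ and $\Psi$. We may add to $\Phi$
any right multiple of $M_1$, and to $\Psi$ any right multiple of $M_0$. Since $M_0$ and
$M_1$ are invertible modulo $t^n$, we can arrange $\Phi\equiv\Psi\equiv I$ modulo $t^n$.
Put
\[
E=\begin{pmatrix}I&\Phi\\0&I\end{pmatrix}
\begin{pmatrix}I&0\\-\Psi&I\end{pmatrix}
\begin{pmatrix}I&\Phi\\0&I\end{pmatrix}
\begin{pmatrix}0&-I\\I&0\end{pmatrix}
=\begin{pmatrix}2\Phi-\Phi\Psi\Phi&\Phi\Psi-I\\I-\Psi\Phi&\Psi\end{pmatrix}.
\]
Then $E\in SL(\Lambda,(t^n))$, and the class in $\coker M_1$ of the first component
of $E(x,y)$ is $\varphi([x])$. Hence $E$ maps the image of $M_0\oplus I$ onto that of
$M_1\oplus I$. Both matrices are injective, so $E(M_0\oplus I)F=M_1\oplus I$ for an
invertible $F$. Reducing modulo $t^n$ gives $F\equiv I$. In particular the unit
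$\det F$ equals $1$.
\end{proof}

\begin{lemma}\label{defect}
For all $k,d\geq1$ there exist $G\in SL(\Lambda,(t^{2d}))$ and a $d$-path from
$I-t^kA^k$ to $(I-t^kB^k)\oplus G$ which induces the inverse of {\rm(\ref{Riso})}.
\end{lemma}

\begin{proof}
The matrices $I-t^kA^k$ and $I-t^kB^k$ have the same determinant. By Lemma
\ref{separate} they are joined by $\infty$-paths to matrices $M_0$ and $M_1$ which are
congruent modulo $t^{2d}$. Transport the inverse of (\ref{Riso}) to an isomorphism
$\varphi:\coker M_0\to\coker M_1$, and take $E,F$ from Lemma \ref{fitting}. Suppressing
identity blocks, we have
\[(E\oplus E^{-1})(M_0\oplus I)(F\oplus F^{-1})=M_1\oplus G,\qquad G=E^{-1}F^{-1}.\]
The matrices $E\oplus E^{-1}$ and $F\oplus F^{-1}$ have trivial class in
$SK_1(\Lambda,(t^{2d}))$. By (\ref{square}) they are products of matrices
$e_{ij}(\pm t^a)$ with $a\geq d$. Such factors change nothing modulo $t^d$, so they
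define a $d$-path from $M_0$ to $M_1\oplus G$. We complete it by the $\infty$-paths at
the two ends. Since $\coker G=0$, the resulting path induces the required isomorphism.
\end{proof}

If the class of $G$ in $SK_1(\Lambda,(t^{2d}))$ vanishes, then (\ref{square}) gives a
$d$-path from $G$ to $I$. The summand $G$ can then be removed without changing the
induced isomorphism. For $h=(2d)!$ this applies to $G^{\oplus h}$, by Lemma
\ref{finite}. Taking the direct sum of $h$ copies of the path of Lemma \ref{defect}, we
obtain the first assertion of Proposition \ref{torsion}.

\subsection{Tensor powers}
For a matrix $M$ over $\Lambda$ and a square integral matrix $C$, let $M(tC)$ be obtained
by replacing each entry $f(t)$ by the block $f(tC)$. This substitution respects sums and
products. On $K$-groups it is one of the operations studied by Stienstra \cite{Sti}, and
we need only the following property.

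\begin{lemma}\label{operation}
Let $G\in SL(\Lambda,(t^n))$. The class of $G(tC)$ in $SK_1(\Lambda,(t^n))$ depends only
on the shift equivalence class of $C$ over $\Z$.
\end{lemma}

\begin{proof}
Over $\Z$, shift equivalence implies strong shift equivalence, by a theorem of Williams
and Effros (see \cite{Ef,BS}). It is thus enough to compare $C_1C_2$ with $C_2C_1$. The
matrices
\[
\begin{pmatrix}C_1C_2&C_1\\0&0\end{pmatrix},\qquad
\begin{pmatrix}0&C_1\\0&C_2C_1\end{pmatrix}
\]
are conjugate by $\left(\begin{smallmatrix}I&0\\C_2&I\end{smallmatrix}\right)$, so they
give the same class. If $C$ is block triangular, then so is $G(tC)$ after a permutation,
and its off-diagonal block is divisible by $t^n$. Its class is then the sum of the classes
of the diagonal blocks. As $G(0)=I$, the two matrices above give the classes of
$G(tC_1C_2)$ and $G(tC_2C_1)$.
\end{proof}

If $C\geq0$, the substitution takes $\M_d$ into itself. By Lemma \ref{edge} and (a), it
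takes each unfolding within $\M_d$ to a succession of such unfoldings. It therefore takes
$d$-paths to $d$-paths.

Fix $k$ and put
\[
M^{(j)}=I-t^k\bigl(B^{\otimes j}\otimes A^{\otimes(h-j)}\bigr)^k,\qquad
C_j=B^{\otimes(j-1)}\otimes A^{\otimes(h-j)}.
\]
Substitute $tC_j$ for $t$ in the path of Lemma \ref{defect} and reorder the tensor factors.
This gives a $d$-path from $M^{(j-1)}$ to $M^{(j)}\oplus G(tC_j)$, for $1\leq j\leq h$. The
condition on the induced isomorphism in Lemma \ref{defect} is a polynomial identity
\[
E\begin{pmatrix}R\\0\end{pmatrix}=\begin{pmatrix}I\\0\end{pmatrix}
+\bigl((I-t^kB^k)\oplus G\oplus I\bigr)\,T ,
\]
where $E$ is the left factor of the path and $T$ is a matrix over $\Lambda$. This identity
survives the substitution. Hence the new path induces the inverse of the map given by $R$ in
the $j$-th tensor factor.

Concatenation yields a $d$-path from $M^{(0)}$ to
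\[M^{(h)}\oplus G(tC_1)\oplus\cdots\oplus G(tC_h)\]
which induces the inverse of $R^{\otimes h}$. The matrices $C_j$ are mutually shift
equivalent. By Lemmas \ref{operation} and \ref{finite}, the total class of the extra
summands is $h\,[G(tC_1)]=0$, so they can be removed as before. This proves the second
assertion of Proposition \ref{torsion}. \qed

\section{Proofs of Theorems \ref{powers} and \ref{full}}

If $X_A$ is a single point, so is $X_B$ and there is nothing to prove. Otherwise we can
choose $c$ such that all entries of $A^c$ and $B^c$ are at least $2$. Let $(R,S)$ be a shift
equivalence of lag $\ell$, and set $d=d(\ell,c)$ and $h=(2d)!$.

\subsection{Cartesian powers}
The shift equivalence $(R^{\otimes h},S^{\otimes h})$ from $A^{\otimes h}$ to $B^{\otimes h}$
has lag $\ell$, and the $c$-th powers of these two matrices are strictly positive. By
Proposition \ref{torsion} it is $d$-realizable with multiplicity $1$. Proposition
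\ref{product} therefore provides $K$ such that
\[X_A^{\,h}\times X_C\cong X_B^{\,h}\times X_C\]
whenever all entries of $C^c$ are at least $K$. This applies to
$C=A^{\otimes i}\otimes B^{\otimes j}$ as soon as $2^{i+j}\geq K$. Let $n$ be a multiple of $h$
with $2^{n-h}\geq K$. Then the factors of $X_A^{\,n}$ can be replaced by copies of $X_B$, in
groups of $h$ at a time. This proves Theorem \ref{powers}. \qed

\subsection{Full shifts}
By Proposition \ref{torsion}, $(R,S)$ is $d$-realizable with multiplicity $h$. Let $K$ be given
by Proposition \ref{product}. The number of periodic orbits of length $k$ in $X_m$ is
\[\frac1k\sum_{j\mid k}\mu(k/j)\,m^j,\]
where $\mu$ is the M\"obius function. If $m$ is a multiple of $m_0=h\cdot\ell!$, this number is
divisible by $h$ for every $k<\ell$. Proposition \ref{product} then applies to $C=(m)$ for all
such $m\geq K$. This proves Theorem \ref{full}. \qed

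\section{Proof of Theorem \ref{local}}

\subsection{Tensor powers within a genus}
Let $\Af=\widehat\Z\otimes\Q$ be the ring of finite adeles. For an integral $r$-by-$r$ matrix
$A$, let $\bG_A$ be its centralizer in the algebraic group $GL(r)$, and put
\[
\bG_A(\widehat\Z)=\bG_A(\Af)\cap GL(r,\widehat\Z),\qquad
\mathcal H_A=\bG_A(\Q)\,\bG_A(\widehat\Z).
\]

\begin{lemma}\label{classgroup}
The set $\mathcal H_A$ is a subgroup of finite index in $\bG_A(\Af)$ which contains all
commutators.
\end{lemma}

\begin{proof}
The quotient of the centralizer algebra of $A$ by its radical is a product of matrix algebras
over number fields. Let $\bG^1\subset\bG_A$ be the common kernel of the corresponding
determinants. It is an extension of a product of special linear groups over number fields by a
unipotent group. Strong approximation (\cite{PR}, chapter 7) gives
$\bG^1(\Af)\subset\bG^1(\Q)\bG_A(\widehat\Z)$. Hence
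$\mathcal H_A=\bG_A(\Q)\,\bG^1(\Af)\,\bG_A(\widehat\Z)$. Since $\bG^1(\Af)$ contains all
commutators, this set is a subgroup. Its index is the class number of $\bG_A$, which is finite
by Borel's theorem (\cite{PR}, chapter 5).
\end{proof}

Suppose that $B$ is locally conjugate to $A$. By compactness $B=y^{-1}Ay$ for some
$y\in GL(r,\widehat\Z)$. Being similar over $\Q_p$, the two matrices are similar over $\Q$, say
$B=x^{-1}Ax$. Then $\xi=xy^{-1}$ belongs to $\bG_A(\Af)$.

\begin{lemma}\label{tensor}
If $\xi^n\in\mathcal H_A$, then $A^{\otimes n}$ and $B^{\otimes n}$ are conjugate over $\Z$.
\end{lemma}

\begin{proof}
Write $\xi^{\otimes n}=\xi_1\cdots\xi_n$, where $\xi_j$ acts by $\xi$ on the $j$-th tensor factor.
Permutations of the factors commute with $A^{\otimes n}$, so the $\xi_j$ are conjugate in
$\bG_{A^{\otimes n}}(\Af)$. Modulo commutators, $\xi^{\otimes n}$ is thus equal to
$\xi^n\otimes I\otimes\cdots\otimes I$, which lies in $\mathcal H_{A^{\otimes n}}$. By Lemma
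\ref{classgroup} we can write $\xi^{\otimes n}=\gamma\kappa$, with
$\gamma\in\bG_{A^{\otimes n}}(\Q)$ and $\kappa\in\bG_{A^{\otimes n}}(\widehat\Z)$. Then
\[\gamma^{-1}x^{\otimes n}=\kappa\,y^{\otimes n}\in
GL(r^n,\Q)\cap GL(r^n,\widehat\Z)=GL(r^n,\Z),\]
and this matrix conjugates $A^{\otimes n}$ to $B^{\otimes n}$.
\end{proof}

By Lemma \ref{classgroup} the hypothesis of Lemma \ref{tensor} holds for some $n$. If $A$ and $B$
are primitive, then $A^{\otimes n}$ and $B^{\otimes n}$ are primitive and shift equivalent over
$\Z$, hence over $\Z_+$. Theorem \ref{local} now follows from Theorem \ref{powers}. \qed

\subsection{Proof of Corollary \ref{squares}}
Let $D>1$ be squarefree with $\nu$ prime factors, and let $u,v$ be positive integers such that
$u^2-Dv^2=1$. For each positive divisor $e$ of $D$, consider the ideal
$\mathfrak a_e=\Z e+\Z\sqrt D$ of $\mathcal O=\Z[\sqrt D]$. Multiplication by $u+v\sqrt D$ on
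$\mathfrak a_e$ has the matrix
\begin{equation}
A_e=\begin{pmatrix}u&vD/e\\ve&u\end{pmatrix}\in SL(2,\Z).
\end{equation}
We have $\mathfrak a_e^2=e\mathcal O$. Therefore $\mathfrak a_e$ is locally principal, and it is
generated by a finite idele $\xi$ with $\xi^2\in e(\mathcal O\otimes\widehat\Z)^\times$. By Lemma
\ref{tensor}, $A_e\otimes A_e$ is conjugate over $\Z$ to $A_1\otimes A_1$, and so these two positive
matrices are shift equivalent. If $j$ exceeds the lags of these finitely many shift equivalences, then
the shifts $X_{A_e^j}$ have conjugate Cartesian squares.

Suppose that $A_e^j$ and $A_{e'}^j$ are shift equivalent. They are then conjugate over $\Z$, so
$\mathfrak a_{e'}=\lambda\mathfrak a_e$ for some $\lambda\in\Q(\sqrt D)$. Squaring shows that
$e'/(e\lambda^2)$ is a unit. There are four classes of units modulo squares, and each class of
$\Q(\sqrt D)^\times$ modulo squares contains at most two positive divisors of $D$. Given $e$, there are
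thus at most eight possibilities for $e'$. We obtain at least $2^{\nu-3}$ shift equivalence classes, and
$\nu$ is arbitrary. \qed

\section{Comments}

\subsection{The exponent}
In Theorem \ref{powers} the integer $h$ depends only on the lag and on $c$, but its value is surely far
from optimal. Divisibility is needed only to annihilate the class of $G$ in Lemma \ref{defect}, and size
only to make the environment rich. We do not know whether shift equivalent mixing shifts have conjugate
$n$-th powers for all large $n$, or even for $n=2$.

The proof does give $n=2$ when $X_A$ has no periodic orbit of length less than the lag. Indeed, if $X_C$
has no such orbit then there are no marked vertices, and Lemma \ref{recolor} and unfoldings suffice. Taking
$C=A$ and then $C=B$ gives $X_A\times X_A\cong X_B\times X_A\cong X_B\times X_B$.

\subsection{Other coefficient rings}
The question answered by Corollary \ref{rational} makes sense over every dense subring of $\R$ (see
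\cite{BKR}), and our results do not settle it in that generality. For $\Z[1/p]$ one would need the integer
$m$ of Theorem \ref{full} to be a power of $p$. For $\R$ itself the analogue of Lemma \ref{finite} fails, so
that the obstruction can no longer be removed by taking multiples.

\end{document}
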